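\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\thr}{th}
\DeclareMathOperator{\aut}{aut}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\title{On the thresholds of bounded-degree hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an $n$-vertex $k$-uniform hypergraph of bounded maximum degree with $m_1(G)\le d$. Chen, Han, and Luo proved that the threshold of $G$ is $O(n^{-1/d})$ if all subgraphs on at most $\varepsilon n$ vertices stay a constant number of edges below this density. We give a necessary and sufficient condition for that conclusion, and we determine the order of the threshold whenever the conclusion fails. The answer is an explicit covering parameter. As consequences, we prove the Johansson--Kahn--Vu conjecture on the threshold for $F$-factors for every $F$, and we determine the order of the threshold of every bounded-degree planar graph. We also show that every bounded-degree hypergraph on at most $(1-\varepsilon)n$ vertices appears at a constant multiple of its expectation threshold.
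\end{abstract}

\maketitle

\section{Introduction}\label{sec:int}

A basic problem about the binomial random $k$-uniform hypergraph $G^{(k)}(n,p)$ is to decide when it contains a prescribed $k$-uniform hypergraph ($k$-graph) $G$. Throughout, $k\ge2$, $n$ is sufficiently large, and $G$ has at least one edge and exactly $n$ vertices, some of which may be isolated. Let $\thr(G)$ be the value of $p$ at which $G^{(k)}(n,p)$ contains a copy of $G$ with probability $1/2$. By~\cite{BT}, this is a threshold function in the usual sense.

The \emph{expectation threshold} $p_E(G)$ is the least $p$ at which every subgraph of $G$ has at least one copy in expectation. Markov's inequality gives $\thr(G)\ge p_E(G)/2$. Kahn and Kalai~\cite{KK} conjectured that $\thr(G)=O(p_E(G)\log n)$ for graphs. Tran~\cite{Tran} proved this for large classes of graphs, and a proof for all graphs is given in the recent preprint~\cite{OAI}. This leaves the question of how much of the logarithm a given $G$ needs.

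For $G$ of bounded maximum degree, the known answers involve the density
\[
m_1(G)=\max\left\{\frac{e(F)}{v(F)-1}:F\subseteq G,\ v(F)\ge2\right\}.
\]
Kelly, M\"uyesser, and Pokrovskiy~\cite{KMP} deduced $\thr(G)=O(n^{-1/m_1(G)}\log n)$ from the theorem of Frankston, Kahn, Narayanan, and Park~\cite{FKNP}. Extending work of Riordan~\cite{Rio} and of Kahn, Narayanan, and Park~\cite{KNP}, Chen, Han, and Luo~\cite{CHL} proved that $\thr(G)=O(n^{-1/d})$ if $G$ is \emph{$(d,\alpha)$-degenerate}. This means that $m_1(G)\le d$ and that $e(F)\le d(v(F)-1)-\alpha$ whenever $F\subseteq G$ and $2\le v(F)\le\varepsilon n$, where $\alpha,\varepsilon>0$ are constants. For regular graphs, Zhukovskii~\cite{Zhu} reduced $\varepsilon n$ to $\varepsilon\log n$. Without such a hypothesis, fractional powers of $\log n$ occur, as Johansson, Kahn, and Vu~\cite{JKV} showed for factors of strictly balanced graphs.

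In this paper we drop the hypothesis altogether and identify the parameter that governs the threshold. A \emph{rooted graph} is a connected $k$-graph with at least one edge and a distinguished vertex, considered up to isomorphism. A rooted graph $F$ \emph{covers} a vertex $x$ of a $k$-graph $H$ if some embedding of $F$ into $H$ sends the root to $x$. For a finite family $\cF$ of rooted graphs, let $u_H(\cF)$ be the number of vertices of $H$ covered by no member of $\cF$, and put
\[
w_p(F)=n^{v(F)-1}p^{e(F)},\qquad w_p(\cF)=\sum_{F\in\cF}w_p(F).
\]
One expects $\cF$ to leave about $n\exp(-w_p(\cF))$ or more vertices of $G^{(k)}(n,p)$ uncovered. A copy of $G$ can accommodate only $u_G(\cF)$ such vertices.

\begin{definition}
The \emph{covering threshold} $p_*(G)$ is the least $p>0$ such that
\begin{equation}\label{eq:cover}
u_G(\cF)+\tfrac12\ \ge\ n\exp(-w_p(\cF))\qquad\text{for every finite family $\cF$ of rooted graphs.}
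\end{equation}
\end{definition}

It suffices to test families of subgraphs of $G$, so the minimum exists and lies in $(0,1]$. Let $\kappa(G)$ be the least $\kappa\ge1$ such that, for every $s\ge1$, the connected subgraphs of $G$ with $s$ edges fall into at most $\kappa^s$ isomorphism classes.

\begin{theorem}\label{thm:main}
For all $k,\Delta$ there is $C$ such that every $n$-vertex $k$-graph $G$ with $\Delta(G)\le\Delta$ satisfies
\[
\frac{p_*(G)}{100}\ \le\ \thr(G)\ \le\ C\max\left\{p_*(G),\,n^{-1/m_1(G)}\right\}.
\]
Moreover, $\thr(G)\le C\kappa(G)\,p_*(G)$.
\end{theorem}

Thus, if $m_1(G)\le d$, then $\thr(G)=O(n^{-1/d})$ if and only if $p_*(G)=O(n^{-1/d})$, and $\thr(G)=\Theta(p_*(G))$ whenever $p_*(G)\ge n^{-1/d}$. Planar graphs have bounded $\kappa$~\cite{Tut}, so $\thr(G)=\Theta(p_*(G))$ for every planar graph of bounded degree. The upper bounds come from a more general statement, Theorem~\ref{thm:general} below.

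The following explicit consequence contains the bound of~\cite{CHL}.

\begin{corollary}\label{cor:local}
For all $k,\Delta$ there is $C$ with the following property. Let $d>0$, $0<\varepsilon\le1$, $1\le s\le\infty$ and $\alpha\ge d\log\log(2n)/\log n$, all of which may depend on $n$. Let $G$ be an $n$-vertex $k$-graph with $\Delta(G)\le\Delta$ and $m_1(G)\le d$. Suppose that at least $\varepsilon n$ vertices of $G$ lie in no connected subgraph $F$ with $1\le e(F)<s$ and $e(F)>d(v(F)-1)-\alpha$. Then
\[
\thr(G)\le Cn^{-1/d}\max\left\{\log(\ee/\varepsilon),\,(\log n)^{1/s}\right\}.
\]
\end{corollary}

So the bound $O(n^{-1/d})$ needs the degeneracy condition only for subgraphs with fewer than $\log\log n$ edges, only at a positive proportion of the vertices, and with $\alpha$ allowed to tend to zero.

Next, let $F$ be a fixed $k$-graph with at least one edge. For $x\in V(F)$, let $s_x$ be the least number of edges in a subgraph $F'\ni x$ of $F$ with $e(F')=m_1(F)(v(F')-1)\ge1$, or $\infty$ if there is no such subgraph. Put $s(F)=\max_xs_x$.

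\begin{corollary}\label{cor:factor}
For every fixed $F$, and $n$ divisible by $v(F)$, the threshold for an $F$-factor is
\[
\Theta\left(n^{-1/m_1(F)}(\log n)^{1/s(F)}\right).
\]
\end{corollary}

This is the value conjectured by Johansson, Kahn, and Vu~\cite[Conjecture 1.1 and Lemma 1.4]{JKV}. They proved it for strictly balanced $F$ (see~\cite{BHKMP} for the sharp threshold for graphs), and Gerke and McDowell~\cite{GM} proved it for graphs with $s(F)=\infty$.

Finally, if $G$ leaves a linear number of vertices unused, then the logarithm is never needed.

\begin{theorem}\label{thm:almost}
For all $k,\Delta$ and $\varepsilon>0$ there is $C$ such that every $n$-vertex $k$-graph $G$ with $\Delta(G)\le\Delta$ and at least $\varepsilon n$ isolated vertices satisfies $\thr(G)\le Cp_E(G)$.
\end{theorem}

\medskip
\noindent\textbf{Remarks.}
\begin{itemize}
\item The scale $\log\log n$ is best possible. Let $F$ be the square of an $m$-cycle with two edges deleted, where $m\ge8$. Then $m_1(F)=2$, and every subgraph on fewer than $m/2$ vertices lies in the square of a path. Hence an $F$-factor satisfies the hypothesis of Corollary~\ref{cor:local} with $d=2$, $\alpha=\varepsilon=1$ and $s=m/2-1$. Applying~\eqref{eq:cover} to the rootings of $F$ gives $p_*\ge n^{-1/2}((\log n)/m)^{1/(2m-2)}$, which is $\omega(n^{-1/2})$ if $m=o(\log\log n)$. In particular, when $m_1(G)\le d$ the critical size is $\log\log n$, rather than the $\log n$ suggested by the discussion in~\cite[Section 1.2]{Zhu}.

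\medskip
\item For even $\ell\ge4$, arrange $n/\ell$ copies of $K_\ell$ cyclically and join consecutive copies by matchings of size $\ell/2$ to form an $\ell$-regular graph. In~\cite{CHL} its threshold is placed between $n^{-2/\ell}(\log n)^{1/\binom\ell2}$ and $n^{-2/\ell}\log n$. This graph is $\ell$-edge-connected, so Corollary~\ref{cor:local} applies with $d=\ell n/(2n-2)$, $\alpha=1/2$, $\varepsilon=1$ and $s=\binom\ell2$. The lower bound is therefore the right order.

\medskip
\item Some restriction on $G$ is needed in Theorem~\ref{thm:almost}, since Dubroff~\cite{Dub} constructed non-spanning graphs whose thresholds are of larger order than their expectation thresholds.

\medskip
\item Our results concern the order of the threshold in $G^{(k)}(n,p)$. We do not treat the versions in~\cite{CHL} for other host hypergraphs, or with success probability $1-o(1)$ at a constant multiple of the threshold.
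\end{itemize}

\section{Signed counting}\label{sec:signed}

The second moment method loses an exponential factor when small subgraphs of $G$ have only linearly many copies in the random graph. We cancel this loss by giving each copy of $G$ a signed weight that depends on the vertices the copy does not use. The argument combines the orthogonal decomposition into signed subgraph counts (see Janson~\cite{Jan}) with the standard inductive proof, due to Shearer and Dobrushin, that a polymer partition function has no small zeros (see~\cite{SS}). The biased Fourier basis has also been used recently, in a different way, in Li's work on spread measures~\cite{Li}.

We begin with a simple estimate.

\begin{fact}\label{fact:emb}
There is $C_0=C_0(k,\Delta)$ such that the following holds. If $\Delta(G)\le\Delta$ and $q\ge\min\{p_E(G),p_*(G)\}$, then every connected $k$-graph $F$ with an edge has at most $n^{v(F)}(C_0q)^{e(F)}$ embeddings into $G$.
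\end{fact}

\begin{proof}
We may assume $F\subseteq G$. Write $v=v(F)$ and $e=e(F)$, so $v\le ke$. At most $(k\Delta)^{v-1}$ embeddings send a given vertex of $F$ to a given vertex of $G$.

Suppose $q\ge p_*(G)$. Root $F$ anywhere, and let $a\ge1$ be the number of vertices it covers. Then~\eqref{eq:cover} gives $a\le nw_q(F)+1/2$. Hence $a\le2n^vq^e$, and there are at most $a(k\Delta)^{v-1}$ embeddings.

Suppose $q\ge p_E(G)$. Take a maximal collection of vertex-disjoint copies of $F$ in $G$, say $a$ of them. Then $(n^vq^e)^a/a!\ge1$, so $a\le3n^vq^e$. Every embedding meets one of these copies, so there are at most $av^2(k\Delta)^{v-1}$ embeddings.
\end{proof}

We need the embedding lemma for hypergraphs with several kinds of vertices and edges.

\begin{definition}
A \emph{template} $\Gamma$ has a finite vertex set partitioned into classes $U_0,\dots,U_J$, and a set of edges $(c,f)$. Here $c$ is one of finitely many colours, and $f$ is either a $k$-set of vertices or a nonempty sequence of distinct vertices. Each colour $c$ has a probability $p_c\in(0,1]$. Given disjoint nonempty sets $V_0,\dots,V_J$, the \emph{random host} contains each possible edge $(c,f)$ on $\bigcup_jV_j$ independently with probability $p_c$. An \emph{embedding} of $\Gamma$ is an injection that maps each $U_j$ into $V_j$ and maps edges to host edges of the same colour.

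A \emph{piece} is a connected subgraph of $\Gamma$ with at least one edge. Its \emph{type} is its isomorphism class, where isomorphisms preserve classes and colours. For a type $F$, let $N(F)\ge1$ be the number of pieces of that type, let $v_j(F)$ be its number of vertices in class $j$, and put
\[
\mu(F)=\prod_j|V_j|^{v_j(F)}\prod_{(c,f)\in E(F)}p_c.
\]
\end{definition}

\begin{lemma}\label{lem:signed}
For all $k,D$ and $0<\varepsilon<1$ there is $B$ such that the following holds. Let $\Gamma$ be a template in which every vertex lies in at most $D$ edges, and suppose $|U_j|\le(1-\varepsilon)|V_j|$ for all $j$. Let $\cB$ be a set of types, with integers $b_F\ge N(F)$ for $F\in\cB$, such that
\begin{enumerate}[\rm(i)]
\item $\mu(F)\ge B^{v(F)}b_F$ for every $F\in\cB$;
\item for every type $F\notin\cB$ there is $j$ with $v_j(F)\ge1$ and $\mu(F)\ge B^{v(F)}|V_j|$.
\end{enumerate}
Put $b_j=|V_j|-|U_j|$, $I=\cB\cup\{0,\dots,J\}$ and $\sigma=\sum_{i\in I}2^{-b_i}$. Then $\Gamma$ embeds into the random host with probability at least $1-(\ee^\sigma-1)^2$.
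\end{lemma}

\begin{proof}
Take a variable $y_F$ for each type, and for a piece $S$ write $y_S$ for the variable of its type. Define
\[
P(y)=\sum_{E\subseteq E(\Gamma)}\ \prod_{S\text{ a component of }E}y_S,
\]
where isolated vertices are ignored. For each $i\in I$ we define a degree on monomials: $\deg_F$ is the exponent of $y_F$, and $\deg_j$ is given by $\deg_jy_F=v_j(F)$. Let $Q$ be the sum of those terms of the Taylor series of $1/P$ at $0$ that satisfy $\deg_i\le b_i$ for all $i\in I$. This is a polynomial.

\smallskip
\emph{Step 1: from polynomials to random variables.} For a possible host edge $g$ of colour $c$, put $\chi_g=\mathbf 1[g\text{ is present}]/p_c-1$. These variables are independent, with mean $0$ and variance at most $1/p_c$. For a monomial $y^m=\prod_Fy_F^{m_F}$, let $\Gamma_m$ be the disjoint union of $m_F$ copies of each $F$. If $\deg_jy^m\le|V_j|$ for all $j$, define
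\[
\Phi(y^m)=\E_\psi\prod_{g\in E(\Gamma_m)}\chi_{\psi(g)},
\]
where $\psi$ is a uniformly random class-preserving injection. Extend $\Phi$ linearly. It is defined on $PQ$, and $\Phi(1)=1$.

A restriction of a uniform injection is uniform. Hence, for each monomial $y^m$ of $Q$,
\[
\Phi(Py^m)=\E_\psi\prod_{g\in E(\Gamma)}(1+\chi_{\psi(g)})\prod_{g\in E(\Gamma_m)}\chi_{\psi(g)},
\]
where $\psi$ is now a uniform class-preserving injection of the disjoint union of $\Gamma$ and $\Gamma_m$. If $\Gamma$ does not embed, then the first product is always zero. In that case $\Phi(PQ)=0$, so
\begin{equation}\label{eq:fail}
\PP(\Gamma\text{ does not embed})\le\E\left[\Phi(PQ-1)^2\right].
\end{equation}

Distinct monomials give non-isomorphic $\Gamma_m$, so their images under $\Phi$ are orthogonal. Two injections of $\Gamma_m$ give the same edge set exactly when they differ by one of its $\prod_Fm_F!\aut(F)^{m_F}$ automorphisms. Since $M(M-1)\cdots(M-v+1)\ge(M/\ee)^v$ for $v\le M$, we obtain
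\[
\E\left[\Phi(y^m)^2\right]\le\prod_F\left(\frac{m_F\aut(F)\,\ee^{v(F)}}{\mu(F)}\right)^{m_F}.
\]
By connectivity, $\aut(F)\le v(F)(k!D)^{v(F)}$. In a monomial of $PQ$ we have $m_F\le N(F)+b_F\le2b_F$ if $F\in\cB$, and $m_F\le|V_j|$ if $v_j(F)\ge1$. Fix $\rho>0$ with
\begin{equation}\label{eq:rho}
\sum_{v\ge1}(2^{D+1}\rho)^v\le\varepsilon/8.
\end{equation}
If $B$ is large enough, then (i) and (ii) give $\E[\Phi(y^m)^2]\le\prod_F(\rho/9)^{2v(F)m_F}$ for every monomial of $PQ$. By orthogonality and Parseval's identity, the right side of~\eqref{eq:fail} is at most the mean of $|PQ-1|^2$ over the complex torus $\{y:|y_F|=(\rho/9)^{v(F)}\text{ for all }F\}$. It remains to prove $|PQ-1|\le\ee^\sigma-1$ on this torus.

\smallskip
\emph{Step 2: $P$ has no small zeros.} Let $\mathbb D=\{y:|y_F|\le\rho^{v(F)}\text{ for all }F\}$, and fix $y\in\mathbb D$. For $U\subseteq V(\Gamma)$, define $P_U$ like $P$, using only the edges inside $U$. We show by induction on $|U|$ that $P_U\ne0$ and $|P_{U\setminus\{x\}}|\le2|P_U|$ for $x\in U$. We have $P_\emptyset=1$ and
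\[
P_U=P_{U\setminus\{x\}}+\sum_Sy_SP_{U\setminus V(S)},
\]
where $S$ runs over the pieces inside $U$ that contain $x$. At most $2^{Dv}$ pieces on $v$ vertices contain $x$: explore the piece from $x$, recording at each vertex which of its edges are used. By induction, $|P_{U\setminus V(S)}|\le2^{v(S)-1}|P_{U\setminus\{x\}}|$. So by~\eqref{eq:rho} the sum has modulus at most $|P_{U\setminus\{x\}}|/2$, which completes the induction.

The derivative $\partial P/\partial y_F$ is the sum of $P_{V(\Gamma)\setminus V(S)}$ over the pieces $S$ of type $F$. Therefore $|\partial\log P/\partial y_F|\le2^{v(F)}N(F)$ on $\mathbb D$, and for $y,y'\in\mathbb D$,
\begin{equation}\label{eq:lip}
|\log P(y)-\log P(y')|\le\sum_{F:\,y_F\ne y'_F}2(2\rho)^{v(F)}N(F).
\end{equation}
For each $i\in I$, the types with $\deg_iy_F>0$ contribute at most $b_i/4$ to this sum. For $i\in\cB$ this holds because $N(F)\le b_F$ and $2\rho\le1/8$. For a class $j$, the contribution is at most $2|U_j|\sum_v(2^{D+1}\rho)^v\le\varepsilon|V_j|/4\le b_j/4$.

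\smallskip
\emph{Step 3: the truncation error.} Fix $y$ on the torus. For $T\subseteq I$ and $z\in\mathbb C^T$ with all $|z_i|\le3$, let $y(z)_F=y_F\prod_{i\in T}z_i^{\deg_iy_F}$. Since $\sum_i\deg_iy_F\le2v(F)$, we have $y(z)\in\mathbb D$. By~\eqref{eq:lip}, the holomorphic function $z\mapsto P(y)/P(y(z))$ has modulus at most $\prod_{i\in T}\ee^{b_i/4}$. Let $R_T$ be the sum of its Taylor coefficients over the monomials in which each $z_i$, $i\in T$, has exponent greater than $b_i$. Then $R_\emptyset=1$, and Cauchy's estimates give
\[
|R_T|\le\prod_{i\in T}\ee^{b_i/4}3^{-b_i}\le\prod_{i\in T}2^{-b_i}.
\]
Note that $R_T$ is $P(y)$ times the part of the series of $1/P(y)$ with $\deg_i>b_i$ for all $i\in T$. By inclusion--exclusion, $P(y)Q(y)=\sum_{T\subseteq I}(-1)^{|T|}R_T$. Hence $|P(y)Q(y)-1|\le\prod_{i\in I}(1+2^{-b_i})-1\le\ee^\sigma-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
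Let $\Gamma$ be $G$ without its isolated vertices, with one class, $V_0=[n]$, and one colour of probability $p=\Lambda C_0p_E(G)$. Here $\Lambda$ is a large constant, and we may assume $p\le1$. Put every type in $\cB$, with $b_F=N(F)+(k\Delta+3)v(F)^2$. There are at most $2^{k\Delta v^2}$ types on $v$ vertices, so $\sigma<1/100$. By Fact~\ref{fact:emb}, $\mu(F)\ge\Lambda^{e(F)}N(F)\ge B^{v(F)}b_F$. Lemma~\ref{lem:signed} now gives $\thr(G)\le p$.
\end{proof}

We can now state the general result for spanning hypergraphs.

\begin{theorem}\label{thm:general}
For all $k,\Delta$ there is $C$ such that the following holds. Let $G$ be an $n$-vertex $k$-graph with $\Delta(G)\le\Delta$, and let $q\ge p_*=p_*(G)$. Let $\cL$ be the family of rooted graphs $F$ that embed into $G$ and have $w_q(F)<1$. If $w_{p_*}(\cL)\le1$, then $\thr(G)\le Cq$.
\end{theorem}

This gives both upper bounds in Theorem~\ref{thm:main}. If $q=\max\{p_*,n^{-1/m_1(G)}\}$, then $\cL$ is empty. If $q=8k\kappa p_*$ with $\kappa=\kappa(G)$, then $w_{p_*}(\cL)\le\sum_{s\ge1}ks\,\kappa^s(8k\kappa)^{-s}<1$.

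\section{Proof of Theorem~\ref{thm:general}}\label{sec:proof}

We add spare vertices to the random hypergraph, so that Lemma~\ref{lem:signed} has room to embed $G$. We then exchange the spare vertices for unused vertices of $[n]$. Two auxiliary results are needed, and the first performs the exchange. Its proof uses an interpolation in the style of~\cite{BGT}, followed by the one-coordinate-at-a-time comparison of McDiarmid~\cite{McD}.

A \emph{link} is a family of $(k-1)$-subsets of $[n]$. A \emph{spare vertex} with link $L$ is a new vertex $z\notin[n]$ together with the edges $\{z\}\cup f$, $f\in L$. Given $J$, we write $a_j=2^{J-j}$ for $0\le j\le J$.

\begin{lemma}\label{lem:exchange}
Let $G$ be an $n$-vertex $k$-graph with $\Delta(G)\le\Delta$, let $W$ be a fixed $k$-graph on $[n]$, and let $0<t\le1/(2k\Delta)$. Let $\lambda_0,\dots,\lambda_J$ be finite measures on links such that
\begin{equation}\label{eq:load}
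200\sum_{j=0}^J\lambda_j(\{L:S\subseteq L\})\le t^{|S|}\qquad\text{whenever }1\le|S|\le\Delta.
\end{equation}
Independently for each $j$, add to $W$ spare vertices of \emph{level} $j$ whose links form a Poisson process of intensity $100a_j\lambda_j$. Let $\mathcal E$ be the event that some embedding of $G$ into the resulting $k$-graph uses at least $a_j/2$ spare vertices of level $j$ for every $j\ge1$. Then
\[
\PP\left(W\cup G^{(k)}(n,2k\Delta t)\text{ contains }G\right)\ge\PP(\mathcal E).
\]
\end{lemma}

\begin{proof}
Consider configurations of spare vertices in which each one is either \emph{free} or \emph{owned} by a vertex of $[n]$. Call a configuration \emph{successful} if it admits an embedding as in $\mathcal E$ for which the owners of the used owned vertices are distinct and lie outside the image. This is an increasing property. Initially all spare vertices are free, and the probability of success is $\PP(\mathcal E)$.

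We process the levels $j=0,1,\dots,J$ in this order. For $\tau\in[0,1]$, let the free vertices of level $j$ have intensity $100(1-\tau)a_j\lambda_j$, and let each $v\in[n]$ own vertices of level $j$ with intensity $200\tau\lambda_j$. We claim that the probability of success is nondecreasing in $\tau$.

Suppose an unsuccessful configuration becomes successful when we add a free vertex $z$ of level $j$ with link $L$. A witnessing embedding uses $z$. All vertices of levels above $j$ are still free, so it uses at least $1+\sum_{i>j}a_i/2\ge a_j/2$ free vertices. Since $v(G)=n$, the number of vertices of $[n]$ that it misses equals the number of spare vertices that it uses. So at least $a_j/2$ missed vertices own no used spare vertex. The configuration remains successful if any one of them is made the owner of $z$.

The derivative of the probability of success with respect to one Poisson mean is the probability that adding one point of that kind turns failure into success. Write this probability as $\delta(L)$ for a free vertex of level $j$ with link $L$, and as $\delta(L,v)$ for one owned by $v$. We have shown $\sum_v\delta(L,v)\ge a_j\delta(L)/2$. Hence the derivative in $\tau$ is
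\[
\sum_L\lambda_j(L)\Big(200\sum_v\delta(L,v)-100a_j\delta(L)\Big)\ge0,
\]
as claimed.

At the end, each $v\in[n]$ independently owns a Poisson process of links of intensity $\lambda=200\sum_j\lambda_j$, and no vertex is free. Replace each used spare vertex by its owner. We find that the following event has probability at least $\PP(\mathcal E)$:
\begin{quote}
$(*)$ there are sets $R_v$, $v\in[n]$, of size at most $\Delta$, each empty or contained in a link owned by $v$, such that $W\cup\{\{v\}\cup f:f\in R_v,\ v\notin f\}$ contains $G$.
\end{quote}
For one $v$ at a time, replace the links owned by $v$ with a single link $L_v$ that contains each $(k-1)$-set independently with probability $t'=2\Delta t$. We claim that this does not decrease the probability of $(*)$.

Condition on the links of all other vertices, and let $\cR$ be the family of choices of $R_v$ that can be completed to a witness for $(*)$. We may assume $\emptyset\notin\cR$. Before the replacement, the probability of $(*)$ is $1-\ee^{-\eta}$, where $\eta$ is the $\lambda$-measure of the links containing a member of $\cR$. We may assume $\eta>0$. Choose a member of $\cR$ inside each such link, and push $\lambda$ forward to a measure $\pi$ on $\cR$ of total mass $\eta$. By~\eqref{eq:load}, $\pi(\{R:S\subseteq R\})\le t^{|S|}$ for nonempty $S$. Therefore
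\[
\Xi:=\sum_{R\cap R'\ne\emptyset}\pi(R)\pi(R')(t')^{-|R\cap R'|}\le\sum_R\pi(R)\sum_{\emptyset\ne S\subseteq R}(2\Delta)^{-|S|}\le\eta.
\]
Janson's inequality~\cite[Theorem 2.18]{JLR} states that a binomial random set contains no member of an indexed family with probability at most $\exp(-M^2/\overline\Delta)$. Here $M$ is the expected number of members it contains, and $\overline\Delta$ is the expected number of ordered intersecting pairs of them, including the diagonal. Apply it with each $R$ repeated in proportion to $\pi(R)(t')^{-|R|}$, approximating these weights by rationals. It shows that $L_v$ contains no member of $\cR$ with probability at most $\exp(-\eta^2/\Xi)\le\ee^{-\eta}$. This proves the claim.

After all the replacements, each $k$-set is of the form $\{v\}\cup f$ with $f\in L_v$ independently with probability at most $kt'$. The lemma follows.
\end{proof}

There will be about $\log n$ levels, so~\eqref{eq:load} requires the links at most levels to be much thinner than a link in $G^{(k)}(n,p)$. Thinning every edge separately costs too much. Instead we thin certain minimal dense subgraphs as single units, in the spirit of Riordan's coupling of cliques with random hyperedges~\cite{Rio2}. The second auxiliary result describes these units.

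Fix $\beta\ge0$ and $r\in\mathbb N$, and write $h(F)=v(F)-1-\beta e(F)$. A rooted graph $F$ is \emph{tight} if $e(F)\le r$, $\Delta(F)\le\Delta$, $h(F)=0$, and $h(F')>-1$ for every nonempty $F'\subseteq F$. An \emph{atom} is a tight graph with no proper tight subgraph having the same root. A vertex of a $k$-graph is \emph{clean} if it is covered by no rooted graph $F$ with $e(F)\le2r$ and $h(F)<0$.

\begin{lemma}\label{lem:atoms}
Let $x$ be a clean vertex of a $k$-graph $H$, and consider subgraphs of $H$ rooted at $x$. Distinct atoms meet only in $x$. If an edge $g\ni x$ lies in a tight subgraph, then it lies in a unique minimal one, denoted $T(g)$, and $T(g)$ contains at least one and at most $\Delta$ atoms.
\end{lemma}

\begin{proof}
Let $F$ and $F'$ be tight. Since $x$ is clean, $h(F\cap F')=-h(F\cup F')\le0$. Let $I_0\ni x,I_1,\dots,I_m$ be the components of $F\cap F'$. Then $h(F\cap F')=h(I_0)+\sum_{i\ge1}(h(I_i)+1)$, where $h(I_0)\ge0$ and the other terms are positive. So $m=0$ and $h(I_0)=0$. Thus $F\cap F'$ is either the single vertex $x$ or a tight graph. All assertions follow, since each atom contains an edge at $x$.
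\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Choose constants $1/C\ll1/\Lambda\ll\gamma\ll1/k,1/\Delta$. We may assume $Cq\le1$. Put $p=\Lambda q$ and $w=w_q$. Let $J$ be the largest integer with $2^J\le\gamma n$, let $r_j=\lceil\log(2j)\rceil$, and let $r=r_J=\log\log n+O(1)$. We shall use that there are $2^{O(s^2)}$ rooted graphs with at most $s$ edges.

We first choose $\beta\ge0$ and $K\ge1$ so that every rooted graph $F$ with at most $2r$ edges has the following properties.
\begin{enumerate}[(a)]
\item If $h(F)<0$, then $w(F)\le n^{-1/(2r)}$. If $h(F)\le-1$, then $w(F)\le n^{-1/2}$.
\item If $e(F)\le r$ and $1\le w(F)\le J^{2\Delta}$, then $h(F)=0$.
\item If $h(F)=0$, then $w(F)=K^{e(F)}$.
\end{enumerate}
If no rooted graph satisfies the hypothesis of (b), take $\beta=0$ and $K=1$; then all three statements are vacuous. Otherwise let $F_0$ be such a graph, and put $\beta=(v(F_0)-1)/e(F_0)$ and $K=qn^\beta=w(F_0)^{1/e(F_0)}$. Then $w(F)=n^{h(F)}K^{e(F)}$, every nonzero value of $h$ has modulus at least $1/r$, and $1\le K^{2r}\le J^{4\Delta r}\le n^{1/(2r)}$. This gives (a)--(c).

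\smallskip
\emph{Step 1: choosing the vertices of $G$ that go to spare vertices.} Call $x\in V(G)$ \emph{eligible} if it is covered by no member of $\cL$, and is at distance more than $r$ from every connected subgraph $F$ of $G$ with $e(F)\le r$ and $h(F)\le-1$. By (a) and Fact~\ref{fact:emb}, the second condition excludes at most $n^{1/2+o(1)}$ vertices. Every rooted graph $F$ covering an eligible vertex has $w(F)\ge1$. In particular, eligible vertices are clean by (a).

For $j=1,\dots,J$ in turn, we choose a set $\cA_j$ of at most $\Delta$ isomorphism classes of atoms and a set $Y_j$ of eligible vertices. Call a class $A$ \emph{saturated} if it belongs to at least $8\Delta w(A)$ of $\cA_1,\dots,\cA_{j-1}$. The saturated classes have total $w$-weight at most $j/8$. Apply~\eqref{eq:cover} at $p_*\le q$ to these classes together with $\cL$. It shows that at least
\[
n\ee^{-1-j/8}-\tfrac12-n^{1/2+o(1)}\ge n2^{-j/5}/3
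\]
eligible vertices are covered by no saturated class. Label each such vertex by the set of classes of atoms with at most $r_j$ edges that cover it. A label has size at most $\Delta$ by Lemma~\ref{lem:atoms}, so there are $2^{O(r_j^2)}=O(2^{j/4})$ labels. Let $\cA_j$ be a most frequent label, and let $Y_j$ be the set of these vertices that carry it. Then $|Y_j|\ge c\,n2^{-j/2}$, where $c=c(k,\Delta)>0$. Atoms have $w(A)\ge1$ by (c), so
\begin{equation}\label{eq:usage}
|\{j:A\in\cA_j\}|\le8\Delta w(A)+1\le9\Delta w(A)\qquad\text{for every atom }A.
\end{equation}

Define $\theta>0$ by $(k\Delta)^{2\theta}=2^{1/4}$, and let $\ell_j=r_j+\lceil\theta j\rceil$. A ball of radius $2\ell_i$ in $G$ has at most $(k\Delta)^{2\ell_i}=O(2^{i/3})$ vertices. For $j=J,\dots,1$, choose $X_j\subseteq Y_j$ of size $a_j$ one vertex at a time, avoiding the ball of radius $2\ell_i$ around each previously chosen vertex of $X_i$, $i\ge j$. This is possible because the number of vertices to avoid is at most
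\[
\sum_{i\ge j}a_i\cdot O(2^{i/3})=O(\gamma n2^{-2j/3})<|Y_j|.
\]
Let $X=\bigcup_jX_j$, and write $j(x)=j$ for $x\in X_j$. The balls of radius $\ell_{j(x)}$ around the vertices $x\in X$ are pairwise disjoint.

\smallskip
\emph{Step 2: embedding $G$ with spare vertices.} Define a template $\Gamma$ with classes $U_0=V(G)\setminus X$ and $U_j=X_j$, and with the following edges.
\begin{itemize}
\item An edge of $G$ at a vertex $x\in X_j$ gets colour $j$, of probability $p/j^2$, if it lies in no tight subgraph rooted at $x$ with at most $r_j$ edges.
\item Every other edge of $G$ gets colour $0$, of probability $p$.
\item Fix a representative with ordered vertex set for each class $A$ of atoms. A rooted copy of $A$ is then described by $\aut(A)$ vertex sequences, where $\aut(A)\le(k\Delta)^{v(A)-1}$ counts the automorphisms fixing the root. For every $x\in X_j$ and every atom rooted at $x$ with at most $r_j$ edges, say of class $A\in\cA_j$, add one sequence describing it as an edge. We call this edge a \emph{mark}. It has colour $(j,A)$, of probability $\max\{1/w(A),1/j^2\}/\aut(A)$.
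\end{itemize}
Every vertex lies in at most $2\Delta$ edges of $\Gamma$.

Let $V_0=[n]$, and let $|V_1|,\dots,|V_J|$ be independent Poisson variables with means $100a_j$. By Chernoff's bound, $|V_j|\ge50a_j$ for all $j\ge1$ with probability at least $1-\sum_j\ee^{-12a_j}>0.99$. Condition on such sizes. We verify the hypotheses of Lemma~\ref{lem:signed} with $D=2\Delta$ and $\varepsilon=\gamma/3$.

Let $F$ be a piece on $v$ vertices. Let $F^+\subseteq G$ be the connected $k$-graph on $V(F)$ obtained by replacing each mark with the edges of its atom and forgetting colours. Write $e=e(F^+)$, so $v\le ke$. For $x\in X_j\cap V(F)$, let $\omega_x$ be the product of a factor $1/j^2$ for each edge of $F$ of colour $j$ at $x$, and a factor $\max\{1/w(A),1/j^2\}$ for each mark of $F$ of colour $(j,A)$ at $x$. These factors correspond to disjoint nonempty sets of edges of $G$ at $x$, so $\omega_x\ge j^{-2\Delta}$. The atoms are disjoint apart from their roots, so
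\begin{equation}\label{eq:mu}
\mu(F)\ge(k\Delta)^{-v}n^vp^e\prod_{x\in X\cap V(F)}\frac{|V_{j(x)}|}{n}\,\omega_x.
\end{equation}

Suppose first that $F$ contains exactly one vertex $x$ of $X$, with $x\in X_j$. Root $F^+$ at $x$, and recall that $w(F^+)\ge1$. We claim that $w(F^+)\omega_x\ge\exp(-2\Delta e)$. If $e>r_j$ or $w(F^+)>J^{2\Delta}$, this follows from $\omega_x\ge j^{-2\Delta}$. Otherwise $F^+$ is tight, by (b) and the eligibility of $x$, and it has at most $r_j$ edges. So $F$ has no edge of colour $j$. The atoms in $F^+$ are edge-disjoint, so (c) gives $\omega_x\ge K^{-e}=1/w(F^+)$. This proves the claim. By~\eqref{eq:mu},
\[
\mu(F)\ge(k\Delta)^{-v}\Lambda^e\exp(-2\Delta e)|V_j|\ge B^v|V_j|,
\]
which is condition (ii).

Let $\cB$ consist of all the other types. If $F$ contains at least two vertices of $X$, then $F^+$ leaves the ball around each such vertex $x$, and so has at least $\ell_{j(x)}$ vertices in that ball. Thus every $F\in\cB$ satisfies
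\[
\sum_{x\in X\cap V(F)}j(x)\le v/\theta.
\]
Since $|V_j|/n\ge\gamma2^{-j}$, it follows from~\eqref{eq:mu} that $\mu(F)\ge C_1^{-v}n^vp^e$, where $C_1=C_1(k,\Delta,\gamma)$. Distinct pieces of the type of $F$ give distinct embeddings of $F^+$ into $G$. So Fact~\ref{fact:emb} gives
\[
\mu(F)\ge C_1^{-v}(\Lambda/C_0)^eN(F).
\]
A type in $\cB$ on $v$ vertices has at most $2\Delta v$ edges, and it involves only levels up to $v/\theta$ and atoms on at most $v$ vertices. Hence there are $2^{O(v^3)}$ such types. Put $b_F=N(F)+C_2v^3$, with an integer $C_2=C_2(k,\Delta)$ so large that $\sum_{F\in\cB}2^{-b_F}\le0.01$. Condition (i) holds because $\Lambda$ is large. Finally, $b_0=2^J-1$ and $b_j\ge49a_j$ for $j\ge1$, so $\sigma\le0.02$. Lemma~\ref{lem:signed} applies. Removing the conditioning, we conclude that $\Gamma$ embeds with probability at least $0.98$.

\smallskip
\emph{Step 3: thinning the links.} Let $W$ consist of the host $k$-sets of colour $0$ inside $[n]$, so $W$ is distributed as $G^{(k)}(n,p)$. For $z\in V_j$ with $j\ge1$, let $L^0(z)$ and $L^1(z)$ consist of the $(k-1)$-sets $f\subseteq[n]$ for which $\{z\}\cup f$ is present in colour $0$ and in colour $j$, respectively. Let $H_z$ be $W$ together with the spare vertex $z$ with link $L^0(z)$. Call $z$ \emph{good} if it is clean in $H_z$, and \emph{bad} otherwise.

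Let $z\in V_j$ be good. An atom of $H_z$ rooted at $z$, of class $A$, is \emph{marked} if $A\in\cA_j$ and some sequence describing it is present in colour $(j,A)$. A set $f\in L^0(z)$ is \emph{kept} if $T(\{z\}\cup f)$ exists in $H_z$ and contains a marked atom. We give $z$ level $j$ and the link consisting of $L^1(z)$ and the kept sets. A bad vertex $z$ gets level $0$ and the link $L^0(z)\cup L^1(z)$.

Every embedding $\psi$ of $\Gamma$ is an embedding of $G$ into $W$ together with these spare vertices. The only case to check is an edge $g$ of colour $0$ at a vertex $x\in X_j$ for which $z=\psi(x)$ is good. The subgraph $T(g)$ of $G$ has at most $r_j$ edges. So it contains no other vertex of $X$, and all its edges have colour $0$. Its image is therefore a minimal tight subgraph of $H_z$ containing $\psi(g)$, and equals $T(\psi(g))$ by Lemma~\ref{lem:atoms}. Since $T(g)$ contains an atom, which carries a mark in $\Gamma$, the set $\psi(g)\setminus\{z\}$ is kept.

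By (a), a given vertex is bad with probability at most $2^{O(r^2)}\Lambda^{2r}n^{-1/(2r)}=o(1/J)$. By Markov's inequality and a union bound, with probability $1-o(1)$ each $V_j$ has at most $a_j/2$ bad vertices. So the event $\mathcal E$ of Lemma~\ref{lem:exchange} has probability at least $0.9$.

Now condition on $W$. The data attached to different spare vertices are independent. Hence the links at the levels $0,\dots,J$ form independent Poisson processes with intensities $100a_j\lambda_j$, where, with $z_j$ denoting a vertex of $V_j$,
\begin{align*}
\lambda_j(L)&=\PP(z_j\text{ is good and has link }L\mid W)\qquad(j\ge1),\\
\lambda_0(L)&=\sum_{j=1}^J2^{-j}\,\PP(z_j\text{ is bad and has link }L\mid W).
\end{align*}
Fix $S$ with $1\le|S|\le\Delta$. We bound $\sum_j\lambda_j(\{L:S\subseteq L\})$ in three parts.
\begin{itemize}
\item Level $0$ contributes at most $(2p)^{|S|}$.
\item At a level $j\ge1$, the outcomes in which $S$ meets $L^1(z_j)$ contribute at most $\Delta(2p)^{|S|}/j^2$.
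\item In the remaining outcomes every member of $S$ is kept. Fix $f\in S$. The law of $L^0(z_j)$ does not depend on $j$, and it contains $S$ with probability $p^{|S|}$. Its value determines whether $z_j$ is good, and determines the at most $\Delta$ atoms in $T(\{z_j\}\cup f)$ if this graph exists. For one such atom, of class $A$, the sum over $j$ of the probability that it is marked is at most
\[
\sum_{j:\,A\in\cA_j}\left(\frac1{w(A)}+\frac1{j^2}\right)\le9\Delta+2,
\]
by~\eqref{eq:usage}. So these outcomes contribute at most $\Delta(9\Delta+2)p^{|S|}$ over all levels together.
\end{itemize}
Thus~\eqref{eq:load} holds for every $W$ with $t=C_3p$, where $C_3=C_3(\Delta)$. Apply Lemma~\ref{lem:exchange} and average over $W$. We find that $G^{(k)}(n,p+2k\Delta t)$ contains $G$ with probability at least $0.9$. Hence $\thr(G)\le Cq$.
\end{proof}

\section{Proofs of the lower bound and the corollaries}\label{sec:lower}

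\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $p=\thr(G)$, and suppose that $100p<p_*(G)$. Then there is a nonempty family $\cF$ such that $u=u_G(\cF)$ and $w=w_{100p}(\cF)$ satisfy $u+1/2<n\ee^{-w}$. In particular, $w<\log(2n)$. Also $w_p(\cF)\le w/100$. Let $W=G^{(k)}(n,p)$. If $W$ contains $G$, then $u_W(\cF)\le u$. So the event $\mathcal U=\{u_W(\cF)\le u\}$ has probability at least $1/2$.

Suppose $w\le10$. On $\mathcal U$, at least $n(1-\ee^{-w})\ge nw/11$ vertices of $W$ are covered. The expected number of covered vertices is at most $nw/100$. This contradicts Markov's inequality.

Suppose $w>10$, and fix a set $Y$ of $m=\lfloor n^{1/3}\rfloor$ vertices. The expected number of embeddings of members of $\cF$ into $W$ that send the root and another vertex into $Y$ is at most
\[
\frac{m^2}{n}\sum_{F\in\cF}v(F)w_p(F)\le\frac{km^2w}{n}=o(1).
\]
Expose the edges disjoint from $Y$. For $y\in Y$, consider the embeddings that send the root to $y$ and no other vertex into $Y$. Their conditional expected number $Z$ does not depend on $y$, and $\E Z\le w/100$. So $Z\le w/20$ with probability at least $4/5$. In that case, Harris's inequality and $p\le1/2$ show that $y$ has no such embedding with conditional probability at least $\ee^{-2Z}\ge\ee^{-w/10}$. These events are conditionally independent for different $y$, and $m\ee^{-w/10}\ge n^{1/5}$. Therefore, with probability at least $3/4$, the number $M$ of uncovered vertices in $Y$ is at least $m\ee^{-w/10}/2$.

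It follows that $\E[M\mathbf 1_{\mathcal U}]\ge m\ee^{-w/10}/8$. By symmetry, however, $\E[M\mathbf 1_{\mathcal U}]\le mu/n\le m\ee^{-w}$. This is impossible for $w>10$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Let $K=\max\{\log(\ee/\varepsilon),(\log(2n))^{1/s}\}$ and $p=Kn^{-1/d}$. Every rooted subgraph $F$ of $G$ has
\[
w_p(F)=K^{e(F)}n^{v(F)-1-e(F)/d}\ge K.
\]
If $F$ covers one of the vertices in the hypothesis, then $w_p(F)\ge K^s$ or $w_p(F)\ge n^{\alpha/d}$, and the second alternative holds when $s=\infty$. In either case $w_p(F)\ge\log(2n)$. Thus every nonempty family $\cF$ of rooted subgraphs of $G$ satisfies $n\exp(-w_p(\cF))\le1/2$ or $u_G(\cF)\ge\varepsilon n\ge n\exp(-w_p(\cF))$. Hence $p_*(G)\le p$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
Let $G$ be the $F$-factor and $d=m_1(F)=m_1(G)$. The upper bound is Corollary~\ref{cor:local} with $s=s(F)$, $\varepsilon=1/v(F)$ and a sufficiently small constant $\alpha>0$.

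For the lower bound, write $p_*(G)=Kn^{-1/d}$. For each $x$ with $s_x<\infty$, let $F_x$ be a subgraph attaining $s_x$, rooted at $x$. It is connected because it attains the density $m_1(F)$, and its weight at $p_*(G)$ is $K^{s_x}$. Let $\cF$ be the family of these rooted graphs. If $s(F)<\infty$, then $u_G(\cF)=0$, so~\eqref{eq:cover} gives $\sum_xK^{s_x}\ge\log(2n)$ and $K=\Omega((\log n)^{1/s(F)})$. In any case $u_G(\cF)\le n-n/v(F)$, which gives $K=\Omega(1)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{Additional note}

Theorem~\ref{thm:main} determines the order of $\thr(G)$ for a bounded-degree $G$ unless $p_*(G)$ is much smaller than $n^{-1/m_1(G)}$ and, at the same time, $\kappa(G)$ is unbounded. We have not settled this remaining case, although Theorem~\ref{thm:almost} covers it when $G$ has linearly many isolated vertices. We expect the same answer in general.

\begin{conjecture}
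For all $k,\Delta$ there is $C$ such that $\thr(G)\le Cp_*(G)$ for every $k$-graph $G$ with $\Delta(G)\le\Delta$.
\end{conjecture}

The proof of Theorem~\ref{thm:general} fixes in advance which vertices of $G$ go to each level, and it needs every rooted subgraph at those vertices to have weight at least $1$. In the remaining case, \eqref{eq:cover} may hold only because $G$ has very many non-isomorphic neighbourhoods, each of small weight. It then seems necessary to let a host vertex choose its role after the random edges are revealed.

\end{document}
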